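\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\eps}{\epsilon}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\um}{\underline{\mu}}
\newcommand{\p}{\partial}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\large\bf Small localized solutions of the generalized dispersionless Kadomtsev--Petviashvili equation:\\ proof of the breaking criterion, breaking time\\ and structure of the gradient catastrophe}

\vskip 10pt
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the equation $(u_t+u^mu_x)_x+\triangle_\bot u=0$ in $n+1$ dimensions. Santucci and Santini predicted by formal matching that its small localized solutions break if and only if $m(n-1)\le2$. We prove this for every nonzero Schwartz profile, with no zero mass or genericity condition. In particular, we establish breaking for the nonintegrable Khokhlov--Zabolotskaya and modified dKP equations. We find an asymptotic equivalent of the breaking time itself. For these two equations it differs from the formal prediction by a constant factor, which we compute and which can take any positive value. We describe the solution up to and including the breaking time, obtain the exact blow-up rate and, in the nondegenerate case, the cube root singularity. We also prove, for small data, the conjecture of Santucci and Santini on the characteristic form of the solution near breaking. The proof uses an exact change of variables and characteristic coordinates smoothed at a scale that shrinks as breaking approaches.
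\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\label{dkp}
(u_t+u^mu_x)_x+\triangle_\bot u=0,\qquad u(x,y,0)=\eps u_0(x,y),\qquad x\in\RR,\ y\in\RR^d,
\end{equation}
where $m\ge1$ and $d=n-1\ge1$ are integers and $\triangle_\bot$ is the Laplacian in $y$. The equation, called $dKP(m,n)$ in \cite{SS}, models the competition between steepening and diffraction in a nearly plane wave. It is the integrable dKP equation for $(m,n)=(1,2)$, the Khokhlov--Zabolotskaya (KZ) equation for $(1,3)$, and the modified dKP (mdKP) equation for $(2,2)$.

Manakov and Santini derived the longtime breaking of small dKP waves from their formal inverse spectral transform \cite{MS1}. They treated $dKP(1,n)$ by matched asymptotics \cite{MS2}, and Santucci and Santini \cite{SS} extended the matching to all $m$. To state the outcome, put
\begin{equation}\label{var}
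\xi=x+\frac{|y|^2}{4t},\qquad \eta=\frac y{2t},\qquad
\tau(t)=\begin{cases}2\sqrt t,&md=1,\\ \ln t,&md=2,\end{cases}
\end{equation}
and let $G=\cR u_0$ be the profile of the linearized solution, where
\begin{equation}\label{defR}
(\cR F)(\xi,\eta)=\frac1{2\pi}\int_\RR\Big|\frac k{4\pi}\Big|^{d/2}\hat F(k,k\eta)\,
e^{ik\xi-i\frac{\pi d}4{\rm sgn}\,k}\,dk .
\end{equation}
The prediction of \cite{SS} is that small waves break exactly when $md\le2$, and that then
\begin{equation}\label{formal}
u\simeq\eps t^{-d/2}G(\zeta,\eta),\qquad \xi=\zeta+\eps^m\tau(t)G^m(\zeta,\eta).
\end{equation}
The predicted breaking time $t_b$ is thus given by $\eps^m\tau(t_b)=1/a_*$, where
\begin{equation}\label{defA}
A=-\p_\xi(G^m),\qquad a_*=\max A,\qquad \cM=\{A=a_*\}.
\end{equation}
It is also conjectured in \cite{SS} that near breaking $u$ depends on $x$ through $x-2tu$ if $md=1$, and through $x-u^mt\ln t$ if $md=2$. The formal and numerical studies \cite{GKE,DGK} use $x-tu^m$ instead.

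To our knowledge these predictions have not been proved. Rozanova \cite{Roz} proved local well-posedness and the existence of shocks for the KZ equation with $x$-periodic data, and Korpusov \cite{Kor} gave sufficient conditions for the nonexistence of solutions of KZ type equations. The closest rigorous work concerns quasilinear wave equations with compactly supported data on a spacelike plane. John and H\"ormander bounded the lifespan from below in terms of the radiation field (see \cite{Hor}). Alinhac \cite{Al} proved that the bound is sharp when the analogue of $A$ has a unique, nondegenerate maximum. Christodoulou \cite{Chr} developed a geometric theory of shock formation, extended in \cite{Sp,SHLW}; see also \cite{BSV}. Recently Klainerman, Wang, Yang and Yu \cite{KWYY} determined $\lim\eps\ln T_\eps$ for the lifespan $T_\eps$ of three dimensional irrotational flow, without a nondegeneracy condition. These theorems do not cover \eqref{dkp}. Here the planes $t={\rm const}$ are characteristic, the speed of propagation is infinite, and $G$ has in general slowly decaying tails.

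In \S2 we transform \eqref{dkp} exactly into a Riemann equation with a decaying diffraction term. In \S3, which contains the main work, we prove that weak diffraction does not prevent breaking. In \S4 we deduce the breaking criterion and the breaking time. In \S5 we describe the singularity and prove the conjecture for small data. We make no claim about the solution after breaking.

Let $U(t)$ be the unitary Fourier multiplier $e^{-it|l|^2/k}$, where $(k,l)$ is dual to $(x,y)$. By a solution on $[0,T)$ we mean a real $u\in C([0,T);L^2)$, with $u$ and $u_x$ bounded on compact time intervals, such that
\begin{equation}\label{duh}
u(t)=\eps U(t)u_0-\int_0^tU(t-t')(u^mu_x)(t')\,dt'.
\end{equation}
Solutions are unique, and $T_\eps$ denotes the lifespan. We write $\|\cdot\|_j$ for the norm of $H^j(\RR^n)$.

\begin{theorem}
Let $u_0\ne0$ be a real Schwartz function and $s>n/2+3$ an integer. For small $\eps>0$ the solution of \eqref{dkp} is smooth in $(x,y)$ for $0\le t<T_\eps$, and the following hold.

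{\rm(i)} If $md>2$, then $T_\eps=\infty$. Moreover $u=\eps t^{-d/2}\big(G_\eps(\xi,\eta)+o(1)\big)$ uniformly as $t\to\infty$, where $\|G_\eps-G\|_s=O(\eps^m)$.

{\rm(ii)} If $md\le2$, then $a_*>0$, $T_\eps<\infty$ and, as $\eps\to0$,
\begin{equation}\label{life}
T_\eps=(1+o(1))\times\begin{cases}(2a_*\eps)^{-2},&md=1,\\[3pt]
\exp\Big(\dfrac1{a_*\eps^m}-\dfrac{a_1}{a_*^2}\Big),&md=2.\end{cases}
\end{equation}
The constant $a_1$ is given in terms of $u_0$ by \eqref{G1}.

{\rm(iii)} If $md\le2$, there are a time $t_1$, with $\eps^m\tau(t_1)\to0$, and functions $v,\varphi$ of $(\zeta,\eta,t)$ such that
\begin{equation}\label{rep}
u=\eps t^{-d/2}v(\zeta,\eta,t),\qquad \xi=\zeta+\varphi(\zeta,\eta,t),\qquad t_1\le t<T_\eps .
\end{equation}
These functions and their space derivatives of order $<s-n/2$ are continuous up to $t=T_\eps$, and
\begin{equation}\label{conv}
\sup_{t_1\le t\le T_\eps}\big(\|v-G\|_s+\|\varphi-\eps^m\tau(t)G^m\|_s\big)\to0\qquad(\eps\to0).
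\end{equation}
The solution stays bounded, while
\begin{equation}\label{rate}
\lim_{t\uparrow T_\eps}\,(T_\eps-t)\sup_{x,y}\big(-\p_x(u^m)\big)=1 .
\end{equation}

{\rm(iv)} Suppose in addition that the Hessian of $A$ is nonsingular on $\cM$. Then at $t=T_\eps$ formula \eqref{rep} defines a continuous function, which is $C^3$ outside a nonempty set of at most $\#\cM$ points. At each of these points it has a cube root singularity in $x$.
\end{theorem}

\section{Exact reduction to the paraboloidal variables}

We write $|\cdot|_\infty$ for the supremum norm, $\nabla$ and $\triangle$ for the transversal gradient and Laplacian, and $\p$ for any space derivative. We take $\|f\|_j^2=\sum_{|\alpha|\le j}\|\p^\alpha f\|_{L^2}^2$ and $H^\infty=\bigcap_jH^j$. We use Sobolev embedding, interpolation, and the Moser inequalities \cite{Maj}:
\begin{equation}\label{moser}
\begin{aligned}
\|\p^\alpha f\,\p^{\alpha'}g\|_0&\le C(|f|_\infty\|g\|_j+\|f\|_j|g|_\infty),&&|\alpha|+|\alpha'|\le j,\\
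\|[\p^\alpha,f]g\|_0&\le C(|\p f|_\infty\|g\|_{j-1}+\|\p f\|_{j-1}|g|_\infty),&&|\alpha|\le j,\\
\|H(f)\|_j&\le C\|H\|_{C^j}(1+|f|_\infty)^{j-1}\|f\|_j,&&H(0)=0 .
\end{aligned}
\end{equation}

The local theory is standard (cf.\ \cite{IN,Roz}). We need it for the equation
\begin{equation}\label{gen}
q_t+\gamma(t)q^mq_\xi+\beta(t)\p_\xi^{-1}\triangle q=0
\end{equation}
with continuous coefficients, understood in Duhamel form with propagator $U(\int\beta)$.

\begin{lemma}\label{local}
Solutions of \eqref{gen} in the class of \S1 are unique. An $H^\infty$ datum gives a local solution, continuous in $H^\infty$ and depending continuously on the datum. It satisfies
\begin{equation}\label{std}
\tfrac d{dt}\|q\|_j\le C_j|\gamma|\,(|q|_\infty+|\p q|_\infty)^m\|q\|_j,
\end{equation}
and it continues as long as $q$ and $\p q$ stay bounded. If $\p_\xi^{-1}q\in H^\infty$ initially, then $\p_\xi^{-1}q$ is continuous in $H^\infty$.
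\end{lemma}

\begin{proof}
The propagator is unitary and commutes with derivatives, so it drops out of all energy identities. The $L^2$ identity for the difference of two solutions involves only their values and $\xi$-derivatives, and gives uniqueness. For existence, replace $q^mq_\xi$ by $\Pi((\Pi q)^m\p_\xi\Pi q)$, with $\Pi$ a mollifier in $\xi$ alone. This gives an ODE in $H^j$ for $j>n/2$. The bound \eqref{std} follows from \eqref{moser} uniformly in $\Pi$, and one passes to the limit as for symmetric hyperbolic systems \cite{Maj}. The $H^j$ estimate for a difference gives continuous dependence. The last claim follows from Duhamel's formula, since the nonlinearity is a $\xi$-derivative.
\end{proof}

Define $(\cL_tq)(x,y)=t^{-d/2}q(\xi,\eta)$, with $\xi,\eta$ as in \eqref{var}. The first identity below is the lens transformation of Schr\"odinger theory, applied at each frequency $k$.

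\begin{lemma}\label{linear}
The operator $2^{d/2}\cR$ is unitary on $L^2$, and for $t>0$
\begin{equation}\label{lens}
U(t)=\cL_t\,U(-\tfrac1{4t})\,\cR,\qquad \p_\xi\cR=\cR\p_x,\qquad\p_{\eta_i}\cR=-\cR\,y_i\p_x .
\end{equation}
The profile $G$ is real, belongs to $H^\infty$, and has $a_*>0$. For every $j$,
\begin{equation}\label{tail}
\|U(t)G-G\|_j\le C_j|t|,\qquad\|G\|_{H^j(|\xi|>R)}\le C_jR^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Unitarity is Plancherel's theorem with $l=k\eta$, and the last two identities in \eqref{lens} follow by differentiating \eqref{defR}. They show that $U(-\frac1{4t})\cR F=\cR[F(x+|y|^2/4t,y)]$. After a Fourier transform in $x$, the operator $U(t)$ becomes $e^{i(t/k)\triangle}$, whose kernel is
\[
\Big|\frac k{4\pi t}\Big|^{d/2}e^{-i\frac{\pi d}4{\rm sgn}\,k}\,e^{ik|y-y'|^2/4t}.
\]
Expanding $|y-y'|^2$ gives the first identity.

Every derivative of $G$, and also $\p_\xi^{-1}\triangle G=\cR(|y|^2\p_xu_0)$, is the image under $\cR$ of a real Schwartz function. This gives $G\in H^\infty$ and the first bound in \eqref{tail}. Since $G^m$ is nonzero and tends to zero at infinity, $a_*>0$.

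For Schwartz $F$, formula \eqref{defR} gives $|\cR F|\le C\langle\eta\rangle^{-1-d/2}$, where $\langle\eta\rangle=(1+|\eta|^2)^{1/2}$. One integration by parts gives $|\xi\,\cR F|\le C\langle\eta\rangle^{-d/2}$. Hence
\[
\int_{|\xi|>R}|\cR F|^2\le C\int\langle\eta\rangle^{-d}(\langle\eta\rangle+R)^{-1}d\eta\le CR^{-1/2}.\qedhere
\]
\end{proof}

Now put $u=\eps\cL_tq$ and $Q(t)=U(\frac1{4t})q(t)=\eps^{-1}\cR U(-t)u(t)$. Then \eqref{duh} is equivalent to
\begin{equation}\label{Q}
Q(t)=G-\eps^m\int_0^t\cN[u/\eps]\,dt',\qquad \cN[f](t)=\cR U(-t)(f^mf_x).
\end{equation}
By \eqref{lens}, $\cN[u/\eps]=t^{-md/2}U(\frac1{4t})(q^mq_\xi)$. Therefore, for $t>0$, $dKP(m,n)$ is exactly
\begin{equation}\label{red}
q_t+\eps^mt^{-md/2}q^mq_\xi+\frac1{4t^2}\p_\xi^{-1}\triangle q=0 .
\end{equation}
Let $u_L=U(t)u_0$ and $I(t)=1+\int_1^tt'^{-md/2}dt'$.

\begin{lemma}\label{early}
There is $c_0>0$ with the following property. If $t\ge1$ and $\eps^mI(t)\le c_0$, then the solution exists and is smooth in space on $[0,t]$, and for every $j$
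\begin{equation}\label{exp}
\|Q(t)-G\|_j\le C_j\eps^mI(t),\qquad
\Big\|Q(t)-G+\eps^m\int_0^t\cN[u_L]\,dt'\Big\|_j\le C_j\big(\eps^mI(t)\big)^2 .
\end{equation}
\end{lemma}

\begin{proof}
On $[0,1]$ we use the vector fields $\p_x$, $\p_{y_i}$ and $2t\p_{y_i}-y_i\p_x$, as is usual for KP equations (cf.\ \cite{HNS}). Each of them, $\Gamma(t)$ say, satisfies $\Gamma(t)U(t)=U(t)\Gamma(0)$ and commutes with $\p_x$ and $\Pi$. Let $[f]_j$ be the $L^2$ norm of the collection of all products of at most $j$ such fields applied to $f$.

The construction of Lemma \ref{local} can be carried out in these norms. Leibniz' rule, an integration by parts in $x$, and Sobolev embedding give
\[
\tfrac d{dt}[u]_j\le C_j[u]_{j'}^m[u]_j,\qquad j'=\lfloor j/2\rfloor+\lfloor n/2\rfloor+2 .
\]
For $j=n+5$ we have $j'<j$, so $[u]_j\le C\eps$ on $[0,1]$ if $\eps$ is small. Since $j'<j$ also for larger $j$, induction gives $[u]_j\le C_j\eps$ for all $j$. By \eqref{duh}, $[u/\eps-u_L]_j\le C_j\eps^m$. Since $\|\cR U(-t)f\|_j\le C[f]_j$, we obtain \eqref{exp} at $t=1$.

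For $t\ge1$, apply \eqref{std} to \eqref{red}. If $c_0$ is small, a continuity argument bounds $\|q\|_{n+2}$, and then \eqref{std} bounds every $\|q\|_j$. The first estimate in \eqref{exp} now follows from \eqref{Q}. It says that $q$ differs from $\cL_t^{-1}u_L=U(-\frac1{4t})G$ by $O(\eps^mI(t))$ in every $H^j$. Hence $\|\cN[u/\eps]-\cN[u_L]\|_j\le C_jt^{-md/2}\eps^mI(t)$, and integration gives the second estimate.
\end{proof}

\section{Wave breaking in the presence of weak diffraction}

In the slow time $\sigma=\eps^m\tau(t)+{\rm const}$, equation \eqref{red} has the form
\begin{equation}\label{model}
q_\sigma+q^mq_\xi+\beta(\sigma)\p_\xi^{-1}\triangle q=0,\qquad q|_{\sigma=0}=q_0,
\end{equation}
with small $\beta$. Ordinary perturbation theory controls $q$ only away from the breaking time of the Riemann equation. The next result controls it up to the singularity.

\begin{proposition}
Given an integer $s>n/2+3$ and $K\ge1$, there is an integer $N$ such that, for every $K'$, there are $\delta_0,C>0$ with the following property. Let $0<\delta\le\delta_0$ and $R\ge1$, let $q_0,g\in H^\infty$ be real, let $\beta$ be continuous, and assume that
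\begin{equation}\label{hyp}
\begin{gathered}
{\rm supp}\,g\subset\{|\xi|\le R\},\qquad\|g\|_{s+1}\le K,\qquad a:=\max(-\p_\xi g^m)\ge1/K,\\
\|q_0\|_N\le K',\qquad\|q_0-g\|_s\le\delta,\qquad0\le\beta\le\delta^3/R .
\end{gathered}
\end{equation}
Then the $H^\infty$ solution of \eqref{model} has a finite lifespan $S$, and $|S-1/a|\le C\delta$. For $\sigma<S$ one has $q(\zeta+\varphi,\eta,\sigma)=v(\zeta,\eta,\sigma)$, where $\mu:=1+\varphi_\zeta>0$ and
\begin{equation}\label{close}
\|v-g\|_s+\|\varphi-\sigma g^m\|_s\le C\delta .
\end{equation}
The functions $v,\varphi$ and their space derivatives of order $<s-n/2$ converge uniformly as $\sigma\uparrow S$. Moreover $\min\mu|_{\sigma=S}=0$, we have $\p_\zeta v^m\le-a/5$ wherever $\mu\le1/2$, and
\begin{equation}\label{rate2}
\lim_{\sigma\uparrow S}\,(S-\sigma)\sup(-\p_\xi q^m)=1 .
\end{equation}
\end{proposition}

The proof occupies the rest of this section. Unfolding the solution along its characteristic surfaces is the idea of \cite{Al,Chr}. It loses derivatives, which those works recover by a Nash--Moser iteration and by a renormalized hierarchy of energies, respectively. We instead truncate the eikonal equation at a frequency proportional to $1/\inf\mu$. A very high norm then grows like a power of $1/\inf\mu$ that does not depend on the number of derivatives, and interpolation controls the low norms. Frequency truncation of the geometry is familiar from the theory of rough waves \cite{ST}, and interpolation against a crude top order bound is used in \cite{BSV}.

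\vskip5pt\noindent{\bf Smoothed characteristic coordinates}\vskip5pt

Fix $\chi_0\in C_0^\infty(-2,2)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1,1]$. Let $\chi=\chi_0(\zeta/R)$, and let $P_\lambda$ be the Fourier multiplier $\chi_0(|(k,l)|/\lambda)$. Given $\varphi$, put
\[
v=q(\zeta+\varphi,\eta,\sigma),\qquad p=\nabla\varphi,\qquad B=v^m+\beta|p|^2,\qquad\um(\sigma)=\inf\mu\le1 .
\]
The exact eikonal equation is $\varphi_\sigma=B$. We define $\varphi$ instead by
\begin{equation}\label{eik}
\varphi_\sigma=\chi P_\lambda B,\qquad\varphi|_{\sigma=0}=0,\qquad\lambda=\Lambda/\um,\qquad\Lambda=\delta^{-1/8}.
\end{equation}
While $q$ is smooth, \eqref{eik} is an ODE on the open set $\{\um>0\}\subset H^s$. Its right side is locally Lipschitz, because $\varphi\mapsto\um$, $\varphi\mapsto B\in L^2$ and $\lambda\mapsto P_\lambda:L^2\to H^s$ are. Its solution is $C^1$ in $H^\infty$ and is supported in $|\zeta|\le2R$. The error in the eikonal equation is
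\[
r=B-\varphi_\sigma=r_1+r_2,\qquad r_1=(1-\chi)B,\qquad r_2=\chi(1-P_\lambda)B .
\]
We write $h=r/\mu$, $h_i=r_i/\mu$ and $w=v-g$.

Suppose for the moment that $\p_\xi^{-1}q_0\in H^\infty$. Let $z$ be $\p_\xi^{-1}\nabla q$ evaluated at $(\zeta+\varphi,\eta)$. The new coordinates replace $\p_\xi$ by $\mu^{-1}\p_\zeta$, $\nabla$ by $\nabla-p\mu^{-1}\p_\zeta$, and $\p_\sigma$ by $\p_\sigma-\varphi_\sigma\mu^{-1}\p_\zeta$. Hence \eqref{model} becomes
\begin{equation}\label{sys}
v_\sigma+\beta\nabla\cdot z=\beta p\cdot\nabla v-hv_\zeta,\qquad z_\zeta=\mu\nabla v-pv_\zeta .
\end{equation}

We use an increasing weight, as in Kato's smoothing estimate. Let $\rho=2+\tanh(\zeta/R)$, so that $1\le\rho\le3$, $0<\rho'\le1$, and $\rho^2/\rho'\le C_0R$ for $|\zeta|\le2R$. Suppose that
\[
V_\sigma+\beta\nabla\cdot Z=F,\qquad Z_\zeta=\nabla(\omega V)+D,\qquad{\rm supp}\,D\subset\{|\zeta|\le2R\}.
\]
Two integrations by parts give
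\[
-2\int\rho\,\omega V\,\nabla\cdot Z=2\int\rho\,(Z_\zeta-D)\cdot Z=-\int\rho'|Z|^2-2\int\rho\,D\cdot Z\le\int\frac{\rho^2}{\rho'}|D|^2 .
\]
Therefore
\begin{equation}\label{en}
\frac d{d\sigma}\int\rho\,\omega V^2\le\int\rho\,(\omega_\sigma V^2+2\omega VF)+C_0R\beta\|D\|_0^2 .
\end{equation}
We apply this to \eqref{sys} in two ways. With $Z=\p^\alpha z$ it holds for
\begin{equation}\label{I}
\omega=1,\quad V=\p^\alpha w,\quad F=\p^\alpha(\beta p\cdot\nabla v-hv_\zeta),\quad
D=\p^\alpha(\varphi_\zeta\nabla v-pv_\zeta+\nabla g).
\end{equation}
With $Z=\p^\alpha z+p\,\p^\alpha v$, and using $p_\zeta=\nabla\mu$, it holds for
\begin{equation}\label{II}
\begin{gathered}
\omega=\mu,\quad V=\p^\alpha v,\quad F=\p^\alpha(\beta p\cdot\nabla v-hv_\zeta)+\beta\nabla\cdot(pV),\\
D=[\p^\alpha,\mu]\nabla v-[\p^\alpha,p]v_\zeta .
\end{gathered}
\end{equation}

The resulting inequalities do not contain $z$, and in integrated form they hold for every $q_0\in H^\infty$. Indeed, \eqref{sys} is valid for any fixed $\varphi$, with $h=(B-\varphi_\sigma)/\mu$. So we may keep $\varphi$ fixed, remove the frequencies $|k|<1/i$ from $q_0$, and let $i\to\infty$ using Lemma \ref{local}. The same argument justifies the equation for $\p_\sigma v_\zeta$ obtained by eliminating $z$ from \eqref{sys}.

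\vskip5pt\noindent{\bf The continuity argument}\vskip5pt

Let $M\ge1$ be an integer, to be fixed later, and put
\[
N=2s+8M+16,\qquad X=1+\|v\|_N+\Lambda^{-2}\|\varphi\|_{N+1}.
\]
{\it Constants $C_0$ depend only on $m,n,s,K$. Constants $C$, and the smallness of $\delta$, may also depend on $M$ and $K'$. None of them depends on $R$.} We work on an interval starting at $\sigma=0$ on which
\begin{equation}\label{boot}
\|w\|_s+\|\varphi-\sigma g^m\|_s\le\delta^{1/2},\qquad X\le\lambda^M .
\end{equation}
Both inequalities are strict at $\sigma=0$. We shall improve both.

By \eqref{boot}, $\mu=1+\sigma\p_\zeta g^m+O(\delta^{1/2})$. Since $\mu>0$, this forces $\sigma\le2/a$, and so $\|v\|_s+\|\varphi\|_s\le C_0$. For $|\zeta|\ge R$ we have $v=w$ and $\mu\ge2/3$. Interpolating with $\|v\|_N+\|\varphi\|_{N+1}\le\lambda^{M+2}$ gives
\begin{equation}\label{mid}
\|v\|_{s+1}+\|\varphi\|_{s+1}\le C\lambda^{1/8}.
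\end{equation}

For $1\le|\alpha|\le N$ we have $\|\p^\alpha v^m-mv^{m-1}\p^\alpha v\|_0\le C\|v\|_{N-1}$. Also $\|\chi f\|_N\le\|f\|_N+C\|f\|_{N-1}$, $\|P_\lambda f\|_N\le\|f\|_N$ and $\beta\||p|^2\|_N\le C\beta\Lambda^2X\le X$. Lower order terms are absorbed by $C\|f\|_{N-1}\le\|f\|_N+C\|f\|_0$. Thus
\begin{equation}\label{BN}
\|B\|_N+\|r\|_N\le C_0X+C,
\end{equation}
where the leading constant does not depend on $N$.

Next, $\|r_2\|_j\le C\lambda^{j-N}X$ for $j\le N$, while $\|\mu^{-1}-1\|_s\le C\um^{-s-1}\|\varphi\|_{s+1}$. By the choice of $N$,
\begin{equation}\label{r2}
\|r_2\|_s+\|h_2\|_s\le C\lambda^{2s+2+M-N}\le C\lambda^{-9},\qquad\text{where }\lambda^{-8}\le\delta .
\end{equation}
We have $r_1=(1-\chi)(w^m+\beta|p|^2)$, and $\mu\ge2/3$ on its support. So $h_1=r_1(1+H(\varphi_\zeta))$ for a fixed smooth $H$ with $H(0)=0$, and
\begin{equation}\label{r1}
\|r_1\|_{s-1}+\|h_1\|_{s-1}\le C\delta^{1/2},\quad\|r_1\|_s\le C(\|w\|_s+\delta^3\lambda^{1/8}),\quad\|h_1\|_s\le C\delta^{1/2}\lambda^{1/8}.
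\end{equation}
In particular $r$ and $h$ are $O(\delta^{1/2})$ in $C^1$.

From the identity
\begin{equation}\label{phis}
\varphi_\sigma-g^m=v^m-g^m+\beta|p|^2-r
\end{equation}
we get $\mu_\sigma=\p_\zeta g^m+O(\delta^{1/2})$. Hence $|\mu_\sigma|\le C_0$, and $\um$ is Lipschitz with constant $C_0$. Where $\mu\le1/2$ we have $\sigma\p_\zeta g^m\le-1/2+O(\delta^{1/2})$, so that
\begin{equation}\label{compr}
\mu_\sigma\le-a/5\quad\text{and}\quad\p_\zeta v^m\le-a/5\qquad\text{wherever }\mu\le1/2 .
\end{equation}
Thus, at each point, $\mu$ keeps decreasing at rate at least $a/5$ once it reaches $1/2$. It follows that $\um(\sigma')\ge\min\{\frac12,\um(\sigma)+\frac a5(\sigma-\sigma')\}$ for $\sigma'\le\sigma$, whence
\begin{equation}\label{int}
\int_0^\sigma\frac{d\sigma'}{\um}\le C_0\big(1+|\ln\um(\sigma)|\big),\qquad\int_0^\sigma\frac{d\sigma'}{\um^{1/4}}\le C_0 .
\end{equation}

\vskip5pt\noindent{\bf The low order estimate}\vskip5pt

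Use \eqref{en} with \eqref{I}, for $|\alpha|\le s$. By \eqref{mid} and \eqref{r2},
\[
R\beta\|D\|_0^2\le C\delta^3\lambda^{1/4}\le C\delta^2\um^{-1/4},\qquad
\|\beta p\cdot\nabla v-h_2v_\zeta\|_s\le C\delta\,\um^{-1/8}.
\]
The remaining term is $h_1v_\zeta=h_1w_\zeta$. An integration by parts, \eqref{moser} and \eqref{r1} give
\[
\Big|\int\rho V\p^\alpha(h_1w_\zeta)\Big|\le C\|h_1\|_s\|w\|_s^2\le C\um^{-1/8}\|w\|_s^2 .
\]
So $E_s=\sum_{|\alpha|\le s}\int\rho(\p^\alpha w)^2$ satisfies $E_s'\le C\um^{-1/4}(E_s+\delta^2)$. By \eqref{int} and Gronwall's lemma, $\|w\|_s\le C\delta$. Then \eqref{r2}--\eqref{phis} give
\begin{equation}\label{phis2}
\|\varphi_\sigma-g^m\|_s\le C\delta\,\um^{-1/8}.
\end{equation}
Integrating, we obtain \eqref{close}, which improves the first inequality in \eqref{boot}.

\vskip5pt\noindent{\bf The top order estimate}\vskip5pt

We first show that
\begin{equation}\label{hN}
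\|h\|_{N-1}\le C\delta^{1/(2N)}X .
\end{equation}
Interpolation between $\|r_1\|_0\le C\delta^{1/2}$ and $\|r_1\|_N\le CX$ gives
\[
\|h_1\|_{N-1}\le C(\|r_1\|_{N-1}+|r_1|_\infty\|\varphi\|_N)\le C(\delta^{1/(2N)}+\delta^{1/2}\Lambda^2)X,
\]
and $\delta^{1/2}\Lambda^2=\delta^{1/4}$. For $h_2$, the identity $\mu\p^\alpha h_2=\p^\alpha r_2-[\p^\alpha,\mu]h_2$ and \eqref{r2} give
\[
\um\|h_2\|_N\le C(X+\|h_2\|_{N-1}),\qquad\text{while}\qquad\um\|h_2\|_0\le C\lambda^{-N}X .
\]
Since $\lambda\um=\Lambda$, we find
\[
\|h_2\|_{N-1}\le C(\lambda^{-1}\|h_2\|_N+\lambda^{N-1}\|h_2\|_0)\le C\Lambda^{-1}(X+\|h_2\|_{N-1}).
\]
Absorbing the last term proves \eqref{hN}. This is the step that dictates the choice of $\lambda$. The same commutator identity for $h$, with \eqref{BN} and \eqref{hN}, now yields
\begin{equation}\label{muh}
\Big(\sum_{|\alpha|\le N}\|\mu\p^\alpha h\|_0^2\Big)^{1/2}\le\|r\|_N+C(\|h\|_{N-1}+|h|_\infty\Lambda^2X)\le C_0X+C .
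\end{equation}

Let $E=\sum_{|\alpha|\le N}\int\rho\mu(\p^\alpha v)^2$. We use \eqref{en} with \eqref{II} and sum over $|\alpha|\le N$. There are four kinds of terms.

(a) The terms containing $\mu_\sigma$ contribute at most $C_0X^2$.

(b) By \eqref{moser}, $\|D\|_0\le C(\|v\|_N+\|\varphi\|_{N+1})\le C\Lambda^2X$. So the terms containing $D$ contribute at most $C\delta^3\Lambda^4X^2\le X^2$.

(c) The part of $F$ proportional to $\beta$ is $\beta(2p\cdot\nabla V+V\nabla\cdot p+[\p^\alpha,p]\cdot\nabla v)$. After integrating the first summand by parts, it contributes at most $C\beta\Lambda^2X^2\le X^2$.

(d) Write $\p^\alpha(hv_\zeta)=hV_\zeta+v_\zeta\p^\alpha h+Y_\alpha$, where only the first summand is present if $\alpha=0$. The first summand contributes $\sum\int(\rho r)_\zeta V^2\le X^2$. By \eqref{muh} and the Cauchy--Schwarz inequality, the second contributes at most
\[
6|v_\zeta|_\infty\|v\|_N(C_0X+C)\le C_0X^2+C .
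\]
The remainder $Y_\alpha$ is a sum of products of derivatives of $\p h$ and $\p v_\zeta$, of total order at most $N-2$. Hence
\[
\|Y_\alpha\|_0\le C(|\p h|_\infty\|v\|_N+\|h\|_{N-1}|\p^2v|_\infty)\le C\delta^{1/(2N)}X,
\]
and these terms contribute at most $X^2$.

Altogether $E'\le C_0X^2+C$. Moreover \eqref{eik} gives $\|\varphi_\sigma\|_{N+1}\le C\lambda X$, so that, almost everywhere,
\[
\frac d{d\sigma}\big(\Lambda^{-4}\um\|\varphi\|_{N+1}^2\big)\le(C_0+C\Lambda^{-1})X^2 .
\]
Set $\cE=1+E+\Lambda^{-4}\um\|\varphi\|_{N+1}^2$. Then $X^2\le3\cE/\um$, and therefore
\[
\cE'\le\frac{C_0}{\um}\,\cE+C .
\]
Gronwall's lemma and \eqref{int} give $X\le C\um^{-M_0}$, where $M_0$ depends only on $m,n,s,K$. We now fix $M\ge\max(M_0,1)$, which also fixes $N$. For small $\delta$ we obtain $X\le\frac12\Lambda^M\um^{-M}=\frac12\lambda^M$. This improves the second inequality in \eqref{boot}.

\vskip5pt\noindent{\bf The catastrophe}\vskip5pt

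Let $[0,S)$ be the maximal interval on which $q$ and $\varphi$ exist and \eqref{boot} holds. Then $S\le2/a$. By \eqref{int} and \eqref{phis2}, $\varphi$ has a limit in $H^s$ as $\sigma\uparrow S$. Suppose that $\um(S)>0$. Then $q$ and $\p q$ are bounded on $[0,S)$, so $q$ and $\varphi$ continue past $S$. The improved inequalities show that \eqref{boot} persists, a contradiction. Hence $\min\mu|_{\sigma=S}=0$, and \eqref{close} gives $1-Sa=O(\delta)$.

Eliminating $z$ from \eqref{sys} shows that $\p_\sigma v_\zeta$ is bounded in $L^2$. Apply the inequality $\sup_\zeta\int f^2d\eta\le2\|f\|_0\|f_\zeta\|_0$ to $f=v(\sigma)-v(\sigma')$, and interpolate on unit balls with the $H^s$ bound. It follows that $v$ and its derivatives of order $<s-n/2$ converge uniformly as $\sigma\uparrow S$.

Finally, differentiating $\varphi_\sigma=B-r$ in $\zeta$ gives
\[
(\p_\sigma-2\beta p\cdot\nabla)\mu=\p_\zeta v^m-r_\zeta .
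\]
The integral curves of this vector field have constant $\zeta$ and bounded speed. In the region $|\zeta|<R$, which contains $\{\mu\le1/2\}$, we have $r=r_2$. There $r_\zeta\to0$ uniformly as $\sigma\uparrow S$, by \eqref{r2}. Since $\p_\zeta v^m$ is uniformly continuous, along the curves in this region we have, uniformly,
\[
\mu(\sigma)=\mu(S)+(S-\sigma)\big(-\p_\zeta v^m(\sigma)+o(1)\big).
\]
Now $-\p_\xi q^m=-\p_\zeta v^m/\mu$ is bounded where $\mu>1/2$. Where $\mu\le1/2$, the last formula, \eqref{compr} and $\mu(S)\ge0$ give $(S-\sigma)(-\p_\xi q^m)\le1+o(1)$. Equality holds on a curve ending at a zero of $\mu(S)$. This proves \eqref{rate2}, and shows that $S$ is the lifespan of $q$. The Proposition is proved.\hfill$\square$

\section{The small data Cauchy problem and the breaking time}

\noindent{\bf The case $md>2$}\vskip5pt

Here $I(\infty)<\infty$, so for small $\eps$ Lemma \ref{early} applies at all times. The integral in \eqref{Q} converges in every $H^j$. Hence $Q(t)\to G_\eps$, with $\|G_\eps-G\|_j\le C_j\eps^m$. Since $U(-\frac1{4t})$ tends strongly to the identity, also $q(t)\to G_\eps$. This proves (i).

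\vskip5pt\noindent{\bf The case $md\le2$}\vskip5pt

We shall choose $t_1$ with $\eps^m\tau(t_1)\to0$, so that Lemma \ref{early} applies up to $t_1$. For $t\ge t_1$, equation \eqref{red} is \eqref{model} with
\[
\sigma=\eps^m(\tau(t)-\tau(t_1)),\qquad q_0=q(t_1),\qquad
\beta=\frac{t^{md/2-2}}{4\eps^m}\le\frac{t_1^{md/2-2}}{4\eps^m}.
\]
We take $g=\chi_0(2\xi/R)\,q_0$, with $R\to\infty$ as $\eps\to0$. Then $q_0$ and $g$ tend to $G$ in every $H^j$, so $K$ and $K'$ can be chosen independently of $\eps$. By \eqref{rate2}, either $u$ or $u_x$ is unbounded as $\sigma\uparrow S$. By uniqueness, therefore,
\begin{equation}\label{TS}
\eps^m\big(\tau(T_\eps)-\tau(t_1)\big)=S=1/a+O(\delta),
\end{equation}
provided that we can choose $\delta\to0$ with $\|q_0-g\|_s\le\delta$ and $R\beta\le\delta^3$.

For dKP, take $t_1=\eps^{-1}$, $R=\eps^{-1/4}$ and $\delta=\eps^{1/20}$. By \eqref{tail} and \eqref{exp}, $\|q_0-G\|_s=O(\eps^{1/2})$ and $\|q_0-g\|_s=O(\eps^{1/16})$. Also $R\beta\le\eps^{1/4}\le\delta^3$. Thus \eqref{TS} gives $2\eps\sqrt{T_\eps}\to1/a_*$.

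For $md=2$ we need one more order. Put $q_L=U(-\frac1{4t})G$, which equals $G+O(1/t)$ in every $H^j$ by \eqref{tail}. Since $\|(U(t)-1)\p_\xi f\|_j\le|t|\,\|\triangle f\|_j$, we have, in every $H^j$,
\[
\cN[u_L](t)=t^{-1}U(\tfrac1{4t})(q_L^m\p_\xi q_L)=t^{-1}G^mG_\xi+O(t^{-2}).
\]
The following limit therefore exists in $H^\infty$, and it defines the constant in \eqref{life}:
\begin{equation}\label{G1}
\begin{gathered}
G_1=\lim_{t\to\infty}\Big(G^mG_\xi\ln t-\int_0^t\cR U(-t')(u_L^m\p_xu_L)\,dt'\Big),\\
A_1=-\p_\xi(mG^{m-1}G_1),\qquad a_1=\max_{\cM}A_1 .
\end{gathered}
\end{equation}
Write $\kappa=\eps^m$, and choose $\ln t_1=\kappa^{-1/3}$ and $R=\kappa^{-5}$. Let $\sigma_1=\kappa\ln t_1=\kappa^{2/3}$, so that $\sigma_1^2=o(\kappa)$. The second estimate in \eqref{exp} gives
\[
q_0=U(-\tfrac1{4t_1})Q(t_1)=G+\kappa G_1-\sigma_1G^mG_\xi+o(\kappa)\qquad\text{in }H^s .
\]
By \eqref{tail}, the $H^s$ norm of the right side on $|\xi|>R/2$ is $o(\kappa)$. So $g$ has the same expansion, and $\delta:=\kappa^2+\|q_0-g\|_s=o(\kappa)$. The condition $R\beta\le\delta^3$ holds because $\beta\le1/(4\kappa t_1)$ is smaller than any power of $\kappa$.

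It remains to expand $a$. Uniformly in $(\xi,\eta)$,
\[
-\p_\xi g^m=A+\sigma_1(A^2-G^mA_\xi)+\kappa A_1+o(\kappa).
\]
The substitution $\xi=\zeta+\sigma_1G^m(\zeta,\eta)$ is a diffeomorphism, and it removes the term $G^mA_\xi$ up to $O(\sigma_1^2)$. Hence
\[
a=\max\,(A+\sigma_1A^2+\kappa A_1)+o(\kappa)=a_*+\sigma_1a_*^2+\kappa a_1+o(\kappa).
\]
In the last equality, the lower bound comes from evaluating on the compact set $\cM$. The upper bound holds because $A+\sigma_1A^2\le a_*+\sigma_1a_*^2$ and the maximum points approach $\cM$. Inserting this into \eqref{TS}, we find
\[
\kappa\ln T_\eps=\sigma_1+\frac1a+o(\kappa)=\frac1{a_*}-\kappa\frac{a_1}{a_*^2}+o(\kappa).
\]
This completes the proof of (ii).

\vskip8pt\noindent{\bf Remark 1}. The factor $e^{-a_1/a_*^2}$ cannot be dropped. If $md=2$ and $u$ is a solution, so is $\ell^{-d}u(x,y/\ell,t/\ell^2)$ for every $\ell>0$. This scaling replaces $G$ by $G(\xi,\ell\eta)$, so it leaves $a_*$ unchanged, but it multiplies $T_\eps$ by $\ell^2$. Thus the factor takes every positive value along each such family. The formula $t_b=\exp(1/(a_*\eps^m))$ of \cite{MS2,SS} is asymptotically correct for exactly one $\ell$.

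\vskip5pt\noindent{\bf Remark 2}. Multiple maxima occur in the simplest example. For the KZ equation with $u_0=2e^{-(x^2+|y|^2)/4}$ one has $G=\xi\langle\eta\rangle^{-3}e^{-\xi^2/(4\langle\eta\rangle^2)}$ \cite{MS2}. The maximum $a_*=2e^{-3/2}$ is attained at the two points $\xi=\pm\sqrt6$, $\eta=0$. So a hypothesis of Alinhac's type fails, while the Theorem gives $\eps\ln T_\eps\to e^{3/2}/2$.

\vskip5pt\noindent{\bf Remark 3}. Smallness is necessary in (i). For any $m$ and $n$, the function $q=u/\eps$ solves \eqref{model} with $\sigma=\eps^mt$ and $\beta=\eps^{-m}$. The Proposition therefore shows that the solution breaks for all large $\eps$, and that $\eps^mT_\eps\to1/\max(-\p_xu_0^m)$ as $\eps\to\infty$.

\section{Analytic structure of the gradient catastrophe}

Throughout this section $md\le2$. The functions $v,\varphi,\mu$ are those of the Proposition, regarded as functions of $t$.

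\vskip5pt\noindent{\bf Before breaking}\vskip5pt

Formula \eqref{rep} and the stated regularity are contained in the Proposition. Since $g\to G$, $\delta\to0$ and $\eps^m\tau(t_1)\to0$, the bound \eqref{close} gives \eqref{conv}. In particular $u$ is bounded. Furthermore
\[
\p_x(u^m)=\sigma'(t)\,\p_\xi(q^m),\qquad S-\sigma=(1+o(1))\,\sigma'(t)(T_\eps-t)\quad\text{as }t\uparrow T_\eps .
\]
So \eqref{rate} follows from \eqref{rate2}, and (iii) is proved.

\vskip5pt\noindent{\bf At breaking}\vskip5pt

Assume that the Hessian of $A$ is nonsingular on $\cM$, so that $\cM$ is finite. By \eqref{life} and \eqref{conv}, $\mu|_{t=T_\eps}\to1-A/a_*$ in $C^2$. For small $\eps$, the zeros of $\mu|_{t=T_\eps}$ therefore lie in small balls around the points of $\cM$, on which its Hessian is positive definite. Since $\mu\ge0$, each ball contains at most one zero, and there is at least one zero in all.

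It follows that $(\zeta,\eta)\mapsto(\zeta+\varphi,\eta)$ is a homeomorphism at $t=T_\eps$, and a $C^3$ diffeomorphism away from these zeros. At a zero, $\varphi_{\zeta\zeta}=0$ and $\varphi_{\zeta\zeta\zeta}>0$, while $v_\zeta\ne0$ by \eqref{compr}. Let $(x_b,y_b)$ be the corresponding point. Taylor's formula gives, as $x\to x_b$,
\[
u(x,y_b,T_\eps)-u(x_b,y_b,T_\eps)=\eps T_\eps^{-d/2}\,v_\zeta\Big(\frac{6(x-x_b)}{\varphi_{\zeta\zeta\zeta}}\Big)^{1/3}(1+o(1)).
\]
This proves (iv), and completes the proof of the Theorem.

\vskip5pt\noindent{\bf The characteristic form near breaking}\vskip5pt

Before breaking, a local formula $u=F(x-\theta(t)u^m,y,t)$ can be obtained from the implicit function theorem. We therefore read the conjecture of \cite{SS} as asserting that $F$ stays regular when $u$ breaks. We call a breaking point the image $(x_b,y_b,T_\eps)$ of a zero of $\mu|_{t=T_\eps}$. No nondegeneracy is assumed now.

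\begin{corollary}
Let $md\le2$, let $\eps$ be small, and let $\theta(t)$ be any positive continuous function near $T_\eps$. Near each breaking point, for $t<T_\eps$,
\[
u=F\big(x-\theta(t)u^m,y,t\big),
\]
where $F$ and its derivatives of order $<s-n/2$ in the first $n$ variables are continuous up to $t=T_\eps$.
\end{corollary}

\begin{proof}
At $t=T_\eps$ and $\eta=\eta_b:=y_b/(2T_\eps)$, the preimage of the breaking point is a compact $\zeta$-interval, possibly a single point, on which $\mu=0$. On a slightly larger open interval we have $\mu<1/2$ for all $(\eta,t)$ near $(\eta_b,T_\eps)$. Since $\zeta+\varphi$ is monotone in $\zeta$, this region covers a neighbourhood of the breaking point in $\{t\le T_\eps\}$. In this region put
\[
\tilde\zeta=x-\theta u^m=\zeta+\varphi-t|\eta|^2-\theta\eps^mt^{-md/2}v^m .
\]
By \eqref{compr}, $\p_\zeta\tilde\zeta\ge\theta\eps^mt^{-md/2}a/5>0$, up to and including $t=T_\eps$. So $\zeta$ is a function of $(\tilde\zeta,y,t)$ with the regularity of $v$ and $\varphi$. Substituting it into $\eps t^{-d/2}v$ gives $F$.
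\end{proof}

The choices $\theta=2t$ for dKP, and $\theta=t\ln t$ for KZ and mdKP, give the conjecture of \cite{SS} for small data. The choice $\theta=t$ gives the form used in \cite{GKE,DGK}. The two forms, which are contrasted in \cite{SS}, are thus both valid near the singularity. What distinguishes the coefficient of \cite{SS} is the longtime statement \eqref{conv}. The conjecture for data of arbitrary size is not settled here.

\end{document}
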